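\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,esint}
\usepackage[colorlinks]{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathcal M}
\newcommand{\one}{\mathbf 1}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title[Riesz transform with slow diffusion]{Riesz transform in the full range $1<p<\infty$\\ on manifolds with slow diffusion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compare $\|\nabla f\|_p$ and $\|\Delta^{1/2}f\|_p$ on manifolds whose heat kernel satisfies two-sided estimates with an arbitrary space-time scaling $\Psi$. We construct doubling surfaces of bounded geometry on which these seminorms are equivalent for all $1<p<\infty$, although the Gaussian upper bound fails. We determine exactly the functions $\Psi$ for which the equivalence can hold, for all $p$ or for a single $p\neq2$: the threshold is $\Psi(r)=r^{2+O(1/\log\log r)}$. On each manifold of the class, we give necessary and sufficient conditions for the equivalence on an interval of exponents around $2$. In particular, the Poincar\'e inequalities in the theorem of Auscher and Coulhon are necessary. The construction also disproves a conjecture of Kajino and Murugan on energy measures, and we prove the corrected statement.
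\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Throughout, $M$ is a complete, connected, non-compact Riemannian manifold, with distance $d$, Riemannian measure $\mu$, non-negative Laplacian $\Delta$ and heat kernel $h_t(x,y)$. We put $P_t=e^{-t\Delta}$ and $V(x,r)=\mu(B(x,r))$. The average of $f$ on a ball $B$ is written $f_B$ or $\fint_Bf$, and $\M$ is the uncentered maximal operator. The symbols $\lesssim$ and $\simeq$ have their usual meaning.

Strichartz \cite{Str} asked for which $M$ and which $p\in(1,\infty)$ one has
\begin{equation}\tag{$E_p$}
\|\nabla f\|_p\simeq\|\Delta^{1/2}f\|_p,\qquad f\in C_0^\infty(M).
\end{equation}
The inequality $\|\nabla f\|_p\lesssim\|\Delta^{1/2}f\|_p$ is called $(R_p)$. It expresses the boundedness of the Riesz transform $T=\nabla\Delta^{-1/2}$. The reverse inequality is called $(RR_p)$. By duality, $(R_p)$ implies $(RR_{p'})$ \cite[Proposition 2.1]{CD03}.

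For $1<p\le2$, Coulhon and Duong \cite{CD99} obtained $(R_p)$ from the doubling property
\begin{equation}\tag{$D$}
V(x,2r)\lesssim V(x,r)
\end{equation}
and a Gaussian upper bound for $h_t$. L.~Chen, Coulhon, Feneuil and Russ \cite{CCFR} showed that a sub-Gaussian bound works as well, so that the Gaussian bound is not necessary in this range. R.~Chen, Jiang, B.~Li and H.-Q.~Li \cite{CJLL} have now proved $(R_p)$ for $1<p\le2$ on every $M$. What is left of Strichartz's question is $(R_p)$ for $p>2$ and $(RR_p)$ for $p<2$. The basic positive result involves the reverse H\"older inequality
\begin{equation}\tag{$RH_q$}
\Big(\fint_B|\nabla u|^q\Big)^{1/q}\lesssim\Big(\fint_{2B}|\nabla u|^2\Big)^{1/2}\quad\text{for all $B$ and all $u$ harmonic in }2B .
\end{equation}

\begin{theorem}[\cite{ACDH,AC,CJKS}]\label{known}
Assume $(D)$ and two-sided Gaussian bounds. Then $(R_q)$ holds for some $q>2$. For $q>2$, $(R_q)$ is equivalent to $(RH_q)$. If the scale-invariant $L^p$ Poincar\'e inequality holds for some $p\in[1,2)$, then $(RR_q)$ holds for $p<q<2$.
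\end{theorem}

When the diffusion is slower, the known results go the other way. On Vicsek manifolds, $(E_p)$ holds only for $p=2$ \cite{CCFR}. Feneuil \cite{Fe} extended this negative result to sub-Gaussian spaces of any walk dimension $m>2$; see also \cite{BCC} for trees. Two questions arise. Under $(D)$, are Gaussian bounds necessary for $(E_p)$ with $p\ne2$, or at least for $(E_p)$ with all $p$? Is the Poincar\'e inequality in Theorem \ref{known} necessary? We answer both.

A \emph{scale function} is a continuous function $\Psi:(0,\infty)\to(0,\infty)$ such that $\Psi(r)/r^2$ is non-decreasing and $\Psi(2r)\lesssim\Psi(r)$. On manifolds we take $\Psi(r)=r^2$ for $r\le1$. We say that $M$ satisfies $(HK_\Psi)$ if it satisfies $(D)$ and
\[
\frac{e^{-C\Phi(d(x,y),t)}}{V(x,\Psi^{-1}(t))}\lesssim h_t(x,y)\lesssim\frac{e^{-c\Phi(d(x,y),t)}}{V(x,\Psi^{-1}(t))},
\quad\text{where }\Phi(R,t)=\sup_{r>0}\Big(\frac Rr-\frac t{\Psi(r)}\Big).
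\]
The Gaussian case is $\Psi(r)=r^2$, and the sub-Gaussian case is $\Psi(r)=\max(r^2,r^m)$. If $\Psi(r)/r^2$ is unbounded, the on-diagonal lower bound rules out the Gaussian upper bound. Put
\begin{equation}\label{rj}
r_j=\inf\{r>0:\Psi(r)\ge2^jr^2\},
\end{equation}
and consider the condition
\begin{equation}\tag{$S$}
\sum_{j\ge1}\frac{r_j}{r_{j+N}}<\infty\quad\text{for some integer }N\ge1,
\end{equation}
in which the terms with $r_{j+N}=\infty$ count as zero. Our main result is the following.

\begin{theorem}\label{main}
For a scale function $\Psi$, the following are equivalent.
\begin{enumerate}
\item[(i)] $\Psi$ satisfies $(S)$.
\item[(ii)] There is a complete surface of bounded geometry which satisfies $(HK_\Psi)$, and $(E_p)$ for every $p\in(1,\infty)$.
\item[(iii)] There is a manifold which satisfies $(HK_\Psi)$, and either $(R_p)$ for some $p>2$ or $(RR_p)$ for some $p<2$.
\end{enumerate}
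\end{theorem}

Suppose that $\Psi(r)=r^{2+C/\log\log r}$ for large $r$. Then $\log(r_{j+1}/r_j)\simeq\log j$, and $(S)$ holds. Conversely, $(S)$ and the arithmetic-geometric mean inequality give $r_{Nj}\ge(cj)^j$ for large $j$, hence $\Psi(r)\le r^{2+C/\log\log r}$ for some $C$ and all large $r$. So Gaussian bounds are not necessary for the Riesz transform in the full range, and Theorem \ref{main} says exactly how far from Gaussian the heat kernel may be. To our knowledge, no doubling manifold with $(E_p)$ for all $p$ and without the Gaussian upper bound was known. When $\Psi(r)/r^2$ is unbounded, our surfaces do not satisfy the scale-invariant $L^q$ Poincar\'e inequality for any $q<\infty$, as the cutoff functions \eqref{cut} show.

The second result determines the exponents on a given manifold. Write $\sigma=\Psi^{1/2}$. The Poincar\'e inequality adapted to $\Psi$ is
\begin{equation}\tag{$P^\Psi_q$}
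\fint_B|f-f_B|\lesssim\sigma(r)\Big(\fint_{2B}|\nabla f|^q\Big)^{1/q}\quad\text{for all balls $B$ of radius $r$ and all smooth }f.
\end{equation}

\begin{theorem}\label{range}
Assume $(HK_\Psi)$, and let $1\le p_-<2<p_+\le\infty$. Then $(E_q)$ holds for all $q\in(p_-,p_+)$ if and only if $(P_q^\Psi)$ holds for all $q\in(p_-,2)$ and $(RH_q)$ holds for all $q\in(2,p_+)$.
\end{theorem}

The necessity of the Poincar\'e inequalities is new even for $\Psi(r)=r^2$. In that case $(E_q)$ always holds near $q=2$, by Theorem \ref{known} and duality, and we obtain a converse to the theorem of Auscher and Coulhon.

\begin{corollary}
Assume $(D)$ and two-sided Gaussian bounds, and let $1\le p<2$. Then $(RR_q)$ holds for all $q\in(p,2)$ if and only if the scale-invariant $L^q$ Poincar\'e inequality holds for all $q\in(p,2)$.
\end{corollary}

The proof uses the whole interval of exponents. We make no claim about exponents separated from $2$ by a gap; for reverse inequalities without a global Poincar\'e inequality, see \cite{DR,He}. We also do not treat manifolds with upper heat kernel bounds only.

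The same threshold appears at small scales. Consider a strongly local regular Dirichlet form on an unbounded complete geodesic space satisfying $(HK_\Psi)$. Kajino and Murugan \cite{KM} proved that its energy measures are absolutely continuous if $\Psi(r)\simeq r^2$ for small $r$. They proved that they are singular if $\liminf_{\lambda\to\infty}\liminf_{r\to0}\lambda^2\Psi(r/\lambda)/\Psi(r)=0$. They conjectured that singularity holds whenever $\Psi(r)/r^2\to0$ as $r\to0$; see \cite{Ka} for examples in support of this.

\begin{theorem}\label{dich}
Let $\Psi$ be a scale function with $\Psi(r)=r^2$ for $r\ge1$ and $\Psi(r)/r^2\to0$ as $r\to0$. Define $r_j$ by \eqref{rj} for $j<0$.
\begin{enumerate}
\item[(a)] If $\sum_{j<0}r_{j-N}/r_j<\infty$ for some $N$, there is a space as above whose energy measures are all absolutely continuous.
\item[(b)] Otherwise, on every space as above, all energy measures are singular.
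\end{enumerate}
\end{theorem}

Part (a) applies if $\Psi(r)=r^2/\log(1/r)$ near $0$, so the conjecture is false.

The idea behind the examples is to put very thin short cuts into the plane at a sequence of scales. They reduce distances by a fixed factor at each of these scales, but they occupy too little area to be felt in any $L^p$ with $p<\infty$. Weights with short cuts go back to the work of Semmes \cite{Se} on strong $A_\infty$ weights.

The paper is organized as follows. Section \ref{conf} proves $(E_p)$ for a class of conformal metrics on $\R^2$, and Section \ref{surf} constructs the surfaces. Section \ref{nec} completes the proof of Theorem \ref{main}. Theorems \ref{range} and \ref{dich} are proved in Sections \ref{exp} and \ref{dir}. The standard facts about $(HK_\Psi)$ that we use are collected in the Appendix.

\section{The Riesz transform on conformal planes}\label{conf}

\begin{proposition}\label{planes}
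Let $\rho$ be a smooth positive function on $\R^2$ such that $\rho^q$ is a Muckenhoupt $A_p$ weight for all $q\in\R$ and $p>1$. Assume that $M=(\R^2,\rho^2dx^2)$ is complete. Then $(E_p)$ holds on $M$ for every $p\in(1,\infty)$.
\end{proposition}

\begin{proof}
By duality it suffices to prove $(R_p)$ for all $p$. We use interpolation, as in the Heinz--Kato inequality. Let $H=-\partial_1^2-\partial_2^2$. Then
\[
d\mu=\rho^2dx,\qquad\Delta=\rho^{-2}H,\qquad|\nabla u|=\rho^{-1}(|\partial_1u|^2+|\partial_2u|^2)^{1/2}.
\]
Fix $k\in\{1,2\}$, $\varepsilon>0$ and $u,g\in C_0^\infty$. Let $\eta_n\in C_0^\infty(\R^2\setminus\{0\})$ tend to $1$ pointwise off the origin, with uniform Mikhlin bounds. Let $m_z$ be the Fourier multiplier with symbol $i\xi_k|\xi|^{2z-1}\eta_n(\xi)$. For $0\le\operatorname{Re}z\le1$ put
\[
v_z=(\Delta+\varepsilon)^{1/2-z}u,\qquad F(z)=e^{(z-1/2)^2}\int\rho^{-2z}(m_zv_z)\,g\,d\mu .
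\]
We use two classical facts. The operators $(\Delta+\varepsilon)^{iy}$ have norm at most $Ce^{C|y|}$ on $L^p(\mu)$, uniformly in $\varepsilon$ \cite{St,Co}. On $L^p(w\,dx)$ with $w\in A_p$, the operators $m_{iy}$ have norm at most $C(1+|y|)^C$, uniformly in $n$ \cite{KW}.

The function $F$ is bounded and continuous on the strip, and holomorphic inside. Put $X=\|(\Delta+\varepsilon)^{1/2}u\|_p\|g\|_{p'}$. Since $\rho^2\in A_p$, we have $|F(iy)|\lesssim X$.

For $z=1+iy$ we have $m_zv_z=m_{iy}Hv_z=m_{iy}(\rho^2\Delta v_z)$. Since $\rho^{2-2p}\in A_p$, the operator $\rho^{-2}m_{iy}\rho^2$ is bounded on $L^p(\mu)$. Moreover
\[
\Delta v_z=\Delta(\Delta+\varepsilon)^{-1}(\Delta+\varepsilon)^{-iy}(\Delta+\varepsilon)^{1/2}u .
\]
Hence $|F(1+iy)|\lesssim X$, and the three lines theorem gives $|F(1/2)|\lesssim X$. As $n\to\infty$, $F(1/2)$ tends to $\int\rho^{-1}(\partial_ku)g\,d\mu$. Therefore $\|\nabla u\|_p\lesssim\|(\Delta+\varepsilon)^{1/2}u\|_p$, and we let $\varepsilon\to0$.
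\end{proof}

\section{Surfaces with slow diffusion}\label{surf}

We prove that (i) implies (ii) in Theorem \ref{main}. If $\Psi(r)/r^2$ is bounded, the Euclidean plane will do. Otherwise let $a=2^N$ and $R_j=r_{2Nj}$. Then $\Psi(R_j)=a^{2j}R_j^2$ and $\sum R_j/R_{j+1}<\infty$. Fix a large integer $j_0$, and define recursively
\[
D_0=1,\qquad L_j=\lfloor R_{j+j_0}/D_{j-1}\rfloor,\qquad D_j=L_jD_{j-1}.
\]
Then $R_{j+j_0}/2\le D_j\le R_{j+j_0}$ for $j\ge1$, and
\begin{equation}\label{param}
L_j\ge a^2,\qquad\sum_jL_j^{-1}<\infty,\qquad\Psi(r)\simeq a^{2j}r^2\ \text{ for }D_j/a\le r\le D_{j+1}.
\end{equation}
Constants in this section may depend on $\Psi$, $a$ and $j_0$.

\emph{Cells} are closed squares, and $\ell(Q)$ is the side length of $Q$. A cell $Q$ of generation $j\ge1$ is divided into cells of generation $j-1$ as follows. Cut $Q$ into $L_j^2$ equal squares. Those which touch $\partial Q$ are the \emph{border children} of $Q$. Cut each of the others into $a^2$ equal squares; these are the \emph{inner children}. The border children cover a proportion $b_j\le\min(3/4,4/L_j)$ of the area of $Q$.

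Choose squares $K_0\subset K_1\subset\cdots$ such that $K_j$ has generation $j$ and is an inner child of $K_{j+1}$. They exhaust $\R^2$, so the cells of each generation tile the plane.

\begin{lemma}\label{touch}
If two cells of the same generation touch, the ratio of their sides is $1$, $a$ or $1/a$. The cells of the generation of $Q$ which touch $Q$ cover its $\ell(Q)/a$-neighbourhood.
\end{lemma}

\begin{proof}
The first claim is clear for two cells with the same parent. Otherwise both are border children, their parents touch, and the ratio is the same as for the parents. We conclude by going up to a common ancestor.

For the second claim, place the origin at a corner of a large ancestor. Each descendant $Q'$ of that ancestor is a square of the grid $\ell(Q')\Z^2$. So $Q$ and the cells touching it are unions of squares of the grid $(\ell(Q)/a)\Z^2$. They therefore cover all squares of this grid which touch $Q$.
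\end{proof}

Let $\rho_j=D_j/\ell(Q)$ on each cell $Q$ of generation $j$. Then
\begin{equation}\label{step}
\rho_{j-1}=\rho_j\ \text{ on border children},\qquad\rho_{j-1}=a\rho_j\ \text{ on inner children}.
\end{equation}
By Lemma \ref{touch}, a Whitney partition of unity gives a smooth function $\rho\simeq\rho_0$ with $|\partial^\alpha\rho|\lesssim\rho^{1+|\alpha|}$. Let $M=(\R^2,\rho^2dx^2)$. This surface has bounded geometry.

For $x\in\R^2$, fix a nested sequence of cells containing $x$, and let $\ell_j(x)$ be the side of the one of generation $j$. For $s>0$, let $j=j(x,s)$ be the least $j\ge0$ with $s<\ell_{j+1}(x)/a$, and put
\[
\theta(x,s)=D_j\,s/\ell_j(x).
\]
Then $\theta(x,s)<D_{j+1}$, and $\theta(x,s)\ge D_j/a$ if $j\ge1$. As $s$ increases, $\theta(x,s)/s$ is divided by $1$ or by $a$ each time $j$ changes. Since $L_j\ge a^2$, it follows that
\begin{equation}\label{qs}
a^{-1}(s'/s)^{1/2}\le\theta(x,s')/\theta(x,s)\le s'/s\qquad(s\le s').
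\end{equation}
Let $B_e(x,s)$ be the Euclidean disc. By Lemma \ref{touch}, applied in generation $j+1$, all cells of generation $j=j(x,s)$ which meet this disc have sides comparable to $\ell_j(x)$.

\begin{lemma}\label{dist}
We have $d(x,y)\simeq\theta(x,|x-y|)$.
\end{lemma}

\begin{proof}
Let $s=|x-y|$ and $j=j(x,s)$. By \eqref{step}, $\rho\gtrsim\rho_j\simeq D_j/\ell_j(x)$ on $B_e(x,s)$. This gives the lower bound. If $j=0$, the straight segment gives the upper bound.

Let $Q$ be a cell of generation $i$. Its descendants which touch $\partial Q$ are border children at every step. So $\rho\simeq D_i/\ell(Q)$ on $\partial Q$, and $\partial Q$ has length $\simeq D_i$ in $M$. The boundary of any child of $Q$ is joined to $\partial Q$ along the boundaries of at most $aL_i$ children, hence by a curve of length $\lesssim D_i$. Summing over generations, a cell of generation $j$ has diameter $\lesssim\sum_{i\le j}D_i\lesssim D_j$. If $j\ge1$, the segment $[x,y]$ meets $\lesssim s/\ell_j(x)$ such cells, and the upper bound follows.
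\end{proof}

\begin{lemma}\label{mom}
For every $q\in\R$ we have $\fint_{B_e(x,s)}\rho^q\,dx\simeq\big(a^jD_j/\ell_j(x)\big)^q$, where $j=j(x,s)$ and the constants depend on $q$.
\end{lemma}

\begin{proof}
For $j=0$ the estimate holds pointwise. On a cell $Q$ of generation $j\ge1$, \eqref{step} gives
\[
\fint_Q(\rho_0/\rho_j)^q\,dx=\prod_{i=1}^j\big(b_i+(1-b_i)a^q\big)\simeq a^{jq},
\]
because $\sum b_i<\infty$. The cells of generation $j$ meeting the disc have total area $\lesssim s^2$, which gives the upper bound. The lower bound follows from the upper bound for $-q$ and the Cauchy--Schwarz inequality.
\end{proof}

\begin{proof}[Proof of {\rm(i)}$\Rightarrow${\rm(ii)}]
By Lemma \ref{dist} and \eqref{qs}, $M$ is complete, and
\begin{equation}\label{balls}
B_e(x,s/C)\subset B(x,r)\subset B_e(x,Cs)\qquad\text{when }r=\theta(x,s).
\end{equation}
Every $r>0$ has this form. Lemma \ref{mom} shows that $\rho^q\in A_p$ for all $q\in\R$ and $p>1$. So $(E_p)$ holds for all $p$, by Proposition \ref{planes}.

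The weight $\rho^2$ is doubling, so Lemma \ref{mom}, \eqref{balls} and \eqref{param} give
\[
V(x,r)\simeq a^{2j}r^2\simeq\Psi(r).
\]
In particular $(D)$ holds. The Dirichlet integral is conformally invariant, so $M$ has the same harmonic functions and capacities as $\R^2$. By \eqref{qs} and \eqref{balls}, for $K$ large the Harnack inequality holds on $B(x,r)$ for non-negative harmonic functions in $B(x,Kr)$, and
\[
\operatorname{Cap}\big(B(x,r),B(x,Kr)\big)\simeq1\simeq V(x,r)/\Psi(r).
\]
The criterion recalled in the Appendix yields $(HK_\Psi)$.
\end{proof}

\section{The reverse inequality and the speed of diffusion}\label{nec}

Clearly (ii) implies (iii). To prove that (iii) implies (i), we show that the set where the energy density of a harmonic function is bounded above and below has holes at each scale $r_j$. The first step of the next proof is a quantitative form of the chain argument of \cite{KM}. The exponent $\nu$ is that of \eqref{vol}.

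\begin{lemma}\label{porous}
Assume $(HK_\Psi)$, and let $\Lambda\ge1$. There is an integer $N$ with the following property. Let $r_*>0$, let $G$ be a bounded set of positive measure, and let $G^*$ be its $4r_*$-neighbourhood. Suppose that $u\in H^1(M)$ is harmonic in $G^*$, and that
\[
1\le\fint_{B(x,r)}|\nabla u|^2\le\Lambda\qquad\text{for all }x\in G\text{ and }0<r\le5r_*.
\]
Then $\sum_{j:\,r_{j+N}\le r_*}(r_j/r_{j+N})^\nu\lesssim\mu(G^*)/\mu(G)$.
\end{lemma}

\begin{proof}
Let $\tau=r_j$, $r=r_{j+N}\le r_*$ and $x\in G$. We claim that, for $N$ large, some $y\in B(x,4r)$ satisfies $d(y,G)\ge\tau$.

Suppose not. Then $\fint_{B(y,4\tau)}|\nabla u|^2\lesssim\Lambda$ for every $y\in B(x,4r)$. By \eqref{PI}, the mean square oscillation of $u$ on $B(y,2\tau)$ is $\lesssim\Lambda\Psi(\tau)$. Likewise, the averages of $u$ on two such balls with centres at distance at most $\tau$ differ by $\lesssim(\Lambda\Psi(\tau))^{1/2}$. Chaining along geodesics from $x$ takes $\lesssim r/\tau$ steps. So, with $c=u_{B(x,2\tau)}$,
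\[
\fint_{B(x,4r)}|u-c|^2\lesssim\Lambda\Psi(\tau)\,r^2/\tau^2=\Lambda2^{-N}\Psi(r).
\]
Then \eqref{cacc} gives $1\lesssim\Lambda2^{-N}$, which is false for $N$ large. This proves the claim.

A geodesic from $x$ to $y$ contains a point at distance exactly $\tau$ from $G$. Hence $B(x,5r)$ contains a ball of radius $\tau/2$ lying in
\[
S_j=\{z:r_j/2<d(z,G)<2r_j\}.
\]
Take a maximal disjoint family of balls $B(x,5r)$ with $x\in G$. Their doubles cover $G$, so \eqref{vol} gives $\mu(S_j)\gtrsim(\tau/r)^\nu\mu(G)$. The sets $S_j$ lie in $G^*$. They have bounded overlap, because $r_{j+k}\le4r_j$ forces $2^k\le\Psi(4r_j)/\Psi(r_j)\lesssim1$. Summing over $j$ proves the lemma.
\end{proof}

\begin{proof}[Proof of {\rm(iii)}$\Rightarrow${\rm(i)}]
By duality we may assume $(RR_p)$ for some $p\in(1,2)$. With \eqref{smooth} this gives
\begin{equation}\label{pp}
\|f-P_tf\|_p\lesssim\sqrt t\,\|\nabla f\|_p .
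\end{equation}
By approximation, \eqref{pp} holds for compactly supported $f\in H^1(M)$.

Let $B$ be a ball of radius $R$, and let $\phi$ be the equilibrium potential of $\overline B$ in $2B$. Thus $0\le\phi\le1$, $\phi=1$ on $B$, $\phi=0$ off $2B$, and $\phi$ is harmonic in $\Omega=2B\setminus\overline B$. Put $w=\Psi(R)|\nabla\phi|^2$. By \eqref{cut}, $\int w\lesssim\mu(B)$. All constants below are independent of $B$.

If $t=\Psi(KR)$ with $K$ large, the heat kernel upper bound and \eqref{vol} give $P_t\phi\le1/2$ on $B$. Then \eqref{pp} gives $\int w^{p/2}\gtrsim\mu(B)$. As $p<2$, H\"older's inequality provides $c>0$ such that $E=\{w\ge c\}$ has measure at least $c\mu(B)$.

For small $\delta>0$, remove three sets from $E$.
\begin{itemize}
\item The points within distance $\delta R$ of $M\setminus\Omega$. By \eqref{ann}, their measure is $\lesssim\delta^\alpha\mu(B)$.
\item The points where $\M w>1/\delta$. Their measure is $\lesssim\delta\mu(B)$.
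\item The points $x$ such that $\fint_{B(x,r)}w<\delta$ for some $r\le R$. The proportion of $E$ in such a ball is at most $\delta/c$. By Vitali's lemma these points have measure $\lesssim\delta\mu(B)$.
\end{itemize}
Fix $\delta$ so small that the remaining set $G$ has measure at least $c\mu(B)/2$. Lemma \ref{porous} applies to a multiple of $\phi$, with $\Lambda=\delta^{-2}$ and $r_*=\delta R/5$, and $G^*\subset2B$. Letting $R\to\infty$, we obtain $\sum_j(r_j/r_{j+N})^\nu<\infty$. Finally
\begin{equation}\label{amgm}
\frac{r_j}{r_{j+\nu N}}\le\max_{0\le i<\nu}\Big(\frac{r_{j+iN}}{r_{j+(i+1)N}}\Big)^\nu,
\end{equation}
so $(S)$ holds with $\nu N$ in place of $N$.
\end{proof}

\section{The range of exponents}\label{exp}

In this section we assume $(HK_\Psi)$ and prove Theorem \ref{range}. We know $(R_q)$ for $q\le2$ from \cite{CJLL}, hence $(RR_q)$ for $q\ge2$. So the theorem follows from Propositions \ref{p1}, \ref{p2} and \ref{p3} below. A covering and chaining argument shows that the ball $2B$ in $(P_q^\Psi)$ and $(RH_q)$ may be replaced by any larger fixed multiple of $B$.

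We begin with the necessity of the Poincar\'e inequalities, which rests on an abstract lemma. It is a variant of Sneiberg's stability theorem \cite{Sn}. Its proof uses truncation commutators of the kind studied in \cite{JRW}.

\begin{lemma}\label{orl}
Let $1<q_1<q<q_2<\infty$. Let $T$ be a linear operator bounded on $L^{q_1}$ and $L^{q_2}$, with $\|g\|_q\lesssim\|Tg\|_q$ for all $g\in L^q$. For $N$ a large integer, put $\varepsilon=1/N$ and $\Theta(t)=\min(t^{q-\varepsilon},t^{q+\varepsilon})$. Then
\[
\int\Theta(|g|)\lesssim\int\Theta(|Tg|)\qquad\text{for all }g\in L^{q_1}\cap L^{q_2}.
\]
\end{lemma}

\begin{proof}
Let $\alpha_j$ be the integral of $|g|^q$ over $\{2^{j-1}<|g|\le2^j\}$, and define $\beta_j$ in the same way from $Tg$. Put
\[
e_k=T(g\one_{|g|\le2^k})-(Tg)\one_{|Tg|\le2^k}=(Tg)\one_{|Tg|>2^k}-T(g\one_{|g|>2^k}).
\]
Estimate the first expression in $L^{q_2}$ and the second in $L^{q_1}$. Since
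\[
|e_k|^q\le2^{k(q-q_1)}|e_k|^{q_1}+2^{k(q-q_2)}|e_k|^{q_2},
\]
we get, with $\gamma=\min(q-q_1,q_2-q)$,
\[
\|e_k\|_q^q\lesssim\sum_j2^{-\gamma|j-k|}(\alpha_j+\beta_j).
\]
The lower bound for $T$, applied to $g\one_{2^k<|g|\le2^{k+N}}$, gives
\[
\sum_{k<j\le k+N}\alpha_j\lesssim\sum_{k<j\le k+N}\beta_j+\|e_k\|_q^q+\|e_{k+N}\|_q^q .
\]
Multiply by $2^{-\varepsilon|k|}$ and sum over $k\in\Z$. Write $X=\sum2^{-\varepsilon|j|}\alpha_j$ and $Y=\sum2^{-\varepsilon|j|}\beta_j$; both are finite. If $\varepsilon\le\gamma/2$, we obtain $NX\lesssim NY+X+Y$, with a constant independent of $N$. So $X\lesssim Y$ for $N$ large, which is the assertion.
\end{proof}

\begin{proposition}\label{p1}
If $(E_q)$ holds for all $q\in(p_-,p_+)$, then $(P_q^\Psi)$ holds for all $q\in(p_-,2)$.
\end{proposition}

\begin{proof}
Let $q$ be the infimum of the exponents $s>1$ for which $(P_s^\Psi)$ holds. By \eqref{PI}, $q\le2$. Suppose that $q>p_-$, and choose $p_-<q_1<q\le2<q_2<p_+$.

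The space $\Delta^{1/2}C_0^\infty$ is dense in $L^q$. Indeed, $C_0^\infty$ is a core for $\Delta$ in $L^q$ \cite{Str}, and the heat kernel upper bound shows that $P_t$ fixes no non-zero element of $L^{q'}$. So the Riesz transform $T$ satisfies the hypotheses of Lemma \ref{orl}. Take $\varepsilon$ from that lemma, so small that $q_1<q-\varepsilon$ and $q+\varepsilon<q_2$. Put
\[
p=q-\varepsilon,\qquad s=\min(2,q+\varepsilon/2).
\]
Then $(P_s^\Psi)$ holds, and $p<s<q+\varepsilon$. We shall prove $(P_p^\Psi)$, which contradicts the definition of $q$.

\medskip\noindent\emph{Step 1.} We show that for each $\delta>0$ there is $\eta>0$ such that, for every ball $B$ of radius $r$ and every locally Lipschitz $u$ with $0\le u\le\sigma(r)$,
\begin{equation}\label{small}
\fint_{4B}|\nabla u|^p\le\eta\quad\Longrightarrow\quad\fint_B|u-u_B|\le\delta\sigma(r).
\end{equation}
Multiply $\mu$ by a constant so that $\mu(B)=1$. Let $\chi$ be the cutoff function \eqref{cut} for $2B$, and put $f=\chi u$ and $g=\Delta^{1/2}f$. By approximation, $g\in L^{q_1}\cap L^{q_2}$ and $Tg=\nabla f$. Write $\eta=\Lambda^{-2\varepsilon}$ with $\Lambda$ large. Since $\|u\nabla\chi\|_{q+\varepsilon}\lesssim1$, Lemma \ref{orl} gives
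\[
\int\Theta(|g|/\Lambda)\lesssim\int\Theta(|\nabla f|/\Lambda)\lesssim\Lambda^{-p}\eta+\Lambda^{-q-\varepsilon}=2\Lambda^{-q-\varepsilon}.
\]
So $g'=g\one_{|g|\le\Lambda}$ and $g''=g-g'$ satisfy
\[
\|g'\|_{q+\varepsilon}\lesssim1,\qquad\|g''\|_p\lesssim\eta^{1/p}.
\]
By \eqref{tail}, $|g|\lesssim1$ outside $8B$. Thus, for $\Lambda$ large, $g''$ is supported in $8B$, and $\|g''\|_1\lesssim\eta^{1/p}$.

On $2B$ we have $Tg'=\nabla u-Tg''$. Hence $\|Tg'\|_{L^p(2B)}\lesssim\eta^{1/p}$, while $\|Tg'\|_{q+\varepsilon}\lesssim1$. By H\"older's inequality, $\|Tg'\|_{L^s(2B)}\lesssim\eta^\kappa$ for some $\kappa>0$.

Let $t=\Psi(r)$ and $v=\Delta^{-1/2}(I-P_t)g''\in H^1(M)$. Then $\nabla(f-v)=Tg'+TP_tg''$. By \eqref{smooth} and the heat kernel upper bound,
\[
\|v\|_p\lesssim\sigma(r)\eta^{1/p},\qquad\|TP_tg''\|_2=\|P_tg''\|_2\lesssim\|g''\|_1\lesssim\eta^{1/p}.
\]
Applying $(P_s^\Psi)$ to $f-v$, we find $\fint_B|u-u_B|\lesssim\sigma(r)(\eta^\kappa+\eta^{1/p})$. This proves \eqref{small}.

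\medskip\noindent\emph{Step 2.} Let $f$ be smooth, and let $m_B$ denote a median of $f$ on $B$. Let $B'\subset B$ have radius $r/2$, and suppose $m_{B'}\ne m_B$. The function
\[
u=\sigma(r)\min\Big(1,\Big(\frac{f-m_B}{m_{B'}-m_B}\Big)_+\Big)
\]
vanishes on at least half of $B$ and equals $\sigma(r)$ on at least half of $B'$. So it violates the conclusion of \eqref{small} for a fixed $\delta$, and therefore
\[
|m_{B'}-m_B|\lesssim\sigma(r)\Big(\fint_{4B}|\nabla f|^p\Big)^{1/p}.
\]
For $x\in B$, apply this along the chain $2B\supset B(x,r)\supset B(x,r/2)\supset\cdots$. As $\sigma(2^{-k}r)\le2^{-k}\sigma(r)$, we get
\[
|f(x)-m_{2B}|\lesssim\sigma(r)\,\M(\one_{8B}|\nabla f|^p)(x)^{1/p}.
\]
Since $p>1$, integration over $B$ and the weak type $(1,1)$ of $\M$ give $(P_p^\Psi)$.
\end{proof}

The other implications adapt arguments of \cite{ACDH,AC,CJKS,Sh} to a general $\Psi$.

\begin{proposition}\label{p2}
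If $1\le p<q<2$, then $(P_p^\Psi)$ implies $(RR_q)$.
\end{proposition}

\begin{proof}
We first note that if $u\in H^1(M)$ vanishes outside a set $U$ of finite measure, then
\begin{equation}\label{atom}
\|\Delta^{1/2}u\|_1\le2\mu(U)^{1/2}\|\nabla u\|_2 .
\end{equation}
This use of positivity is in the spirit of \cite{CJLL}. On $U$ the estimate is the Cauchy--Schwarz inequality. For the complement, let $Q_t=e^{-t\sqrt\Delta}$. Then
\[
\int_{M\setminus U}|u-Q_tu|\le\int_{M\setminus U}Q_t|u|\le\int_U\big(|u|-Q_t|u|\big)\le t\mu(U)^{1/2}\|\nabla u\|_2 .
\]
Divide by $t$ and let $t\to0$.

Let $f\in C_0^\infty(M)$. The sets $U_k=\{\M(|\nabla f|^p)>2^{kp}\}$ are open and bounded; put $\omega_k=\mu(U_k)$. Take a Whitney covering of $U_k$ by balls $B_i$ of radius $s_i$. From \eqref{cut} we get a partition of unity $(\phi_i)$ subordinate to the balls $2B_i$, with $\|\nabla\phi_i\|_2^2\lesssim\mu(B_i)/\Psi(s_i)$. Put
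\[
f_k=f-\sum_i(f-f_{B_i})\phi_i .
\]
The series converges in $H^1$, since $f$ is Lipschitz and $\Psi(r)\ge r^2$. Off $U_k$ we have $f_k=f$ and $|\nabla f_k|=|\nabla f|\le2^k$ almost everywhere. On $B_i$ we have $\nabla f_k=\sum_l(f_{B_l}-f_{B_i})\nabla\phi_l$, and $(P_p^\Psi)$ gives $|f_{B_l}-f_{B_i}|\lesssim2^k\sigma(s_i)$ for the terms which occur. Hence $\int_{U_k}|\nabla f_k|^2\lesssim4^k\omega_k$.

It follows that $\|\nabla f_k\|_2^2\lesssim2^{k(2-p)}\|\nabla f\|_p^p\to0$ as $k\to-\infty$. Also $f_k=f$ for large $k$. So $\Delta^{1/2}f=\sum_kg_k$ in $L^2$, where $g_k=\Delta^{1/2}(f_{k+1}-f_k)$. As $f_{k+1}-f_k$ vanishes off $U_k$, \eqref{atom} gives
\[
\|g_k\|_2\lesssim2^k\omega_k^{1/2},\qquad\|g_k\|_1\lesssim2^k\omega_k .
\]
Therefore
\[
\mu\{|\Delta^{1/2}f|>2^l\}\lesssim\sum_{k>l}2^{k-l}\omega_k+\Big(\sum_{k\le l}2^{k-l}\omega_k^{1/2}\Big)^2 .
\]
Multiply by $2^{lq}$ and sum over $l$. Since $1<q<2$, we get $\|\Delta^{1/2}f\|_q^q\lesssim\sum_k2^{kq}\omega_k$. Since $q>p$, this is $\lesssim\|\nabla f\|_q^q$.
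\end{proof}

\begin{proposition}\label{p3}
If $2<q<p<\infty$, then $(RH_p)$ implies $(R_q)$, and $(R_p)$ implies $(RH_q)$.
\end{proposition}

\begin{proof}
We use the following good-$\lambda$ theorem \cite[Theorem 3.1 and Section 5]{AM}; see also \cite{Sh}. Let $F,G\ge0$ with $F\in L^2$. Suppose that on every ball $B$ one has $F\le F_1+F_2$, where
\[
\Big(\fint_BF_1^2\Big)^{1/2}\lesssim\inf_BG,\qquad\Big(\fint_BF_2^p\Big)^{1/p}\lesssim\inf_B\big(\M(F^2)^{1/2}+G\big).
\]
Then $\|F\|_q\lesssim\|G\|_q$.

Assume $(RH_p)$. Let $f\in C_0^\infty(M)$, $g=\Delta^{1/2}f$, $F=|\nabla f|$ and $G=\M(g^2)^{1/2}$. Given a ball $B$ of radius $r$, let $v\in H_0^1(2B)$ be such that $f-v$ is harmonic in $2B$. Then $\|\nabla v\|_2^2=\int g\,\Delta^{1/2}v$. We split this integral at $4B$, and use \eqref{tail} and then \eqref{PI}:
\[
\|\nabla v\|_2^2\lesssim\|g\|_{L^2(4B)}\|\nabla v\|_2+\sigma(r)^{-1}\|v\|_1\inf_B\M g\lesssim\mu(B)^{1/2}\|\nabla v\|_2\inf_BG .
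\]
So $F_1=|\nabla v|$ is admissible. So is $F_2=|\nabla(f-v)|$, by $(RH_p)$ and because $f-v$ has less energy than $f$ in $2B$. Hence $\|\nabla f\|_q\lesssim\|G\|_q\lesssim\|g\|_q$.

Assume now $(R_p)$, so that $\|\nabla P_t\|_{p\to p}\lesssim t^{-1/2}$. Let $u$ be harmonic in $16B$. Normalize so that $\mu(B)=1$ and $\fint_{16B}|\nabla u|^2=1$. Put $f=(u-u_{8B})\one_{4B}$. By \eqref{PI} and \eqref{cacc}, $\|f\|_\infty\lesssim\sigma(r)$. Let $t_k=2^{-k}\Psi(r)$ and $f_k=P_{t_{k+1}}f-P_{t_k}f$, so that $f=P_{t_0}f+\sum_{k\ge0}f_k$ in $L^2$. Then
\[
\|\nabla P_{t_0}f\|_p\lesssim1,\qquad\|\nabla f_k\|_p\lesssim2^{k/2},\qquad\|\Delta f_k\|_2\lesssim2^k/\sigma(r).
\]
As $f$ is harmonic in $4B$, optional stopping and \eqref{exit} give $|f_k|\lesssim2^{-kn}\sigma(r)$ on $2B$, for every $n$. With the cutoff function $\chi$ for $B$, integration by parts yields
\[
\int_B|\nabla f_k|^2\le2\int\chi^2|f_k||\Delta f_k|+4\int f_k^2|\nabla\chi|^2\lesssim2^{k(1-n)} .
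\]
For $n$ large, H\"older's inequality shows that $\sum_k\|\nabla f_k\|_{L^q(B)}\lesssim1$. Hence $\|\nabla u\|_{L^q(B)}\lesssim1$, which is $(RH_q)$.
\end{proof}

\section{The case of Dirichlet spaces}\label{dir}

\begin{proof}[Proof of Theorem \ref{dich}]
(a) We run the construction of Section \ref{surf} towards small scales. Let $a=2^N$ and $R_j=r_{2Nj}$ for $j<0$, and fix a large $j_0$. Put
\[
D_0=1,\qquad L_j=\lfloor D_j/R_{j-1-j_0}\rfloor,\qquad D_{j-1}=D_j/L_j\qquad(j\le0).
\]
Then $D_j\simeq R_{j-j_0}$, and \eqref{param} holds for negative indices. Take the unit lattice squares as the cells of generation $0$, and subdivide indefinitely. Lemma \ref{touch} remains true, since all cells of generation $0$ have the same side. Define $\rho_j$ as before. Define $\theta(x,s)=D_js/\ell_j(x)$ for $\ell_j(x)/a\le s<\ell_{j+1}(x)/a$ and $j<0$, and $\theta(x,s)=s$ for $s\ge1/a$. Then \eqref{qs} still holds.

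Let $d_i$ be the Riemannian distance given by the smoothed version of $\rho_i$. The proof of Lemma \ref{dist} shows, uniformly in $i$, that $d_i(x,y)\simeq\theta(x,|x-y|)$ if $|x-y|\ge\ell_i(x)/a$, and that $d_i(x,y)\lesssim D_i$ otherwise. By \eqref{qs} and the Arzel\`a--Ascoli argument, a subsequence converges locally uniformly as $i\to-\infty$. The limit is a distance $d$ with $d(x,y)\simeq\theta(x,|x-y|)$. It is proper and has midpoints, so it is geodesic.

By \eqref{step}, $a^i\rho_i$ decreases as $i\to-\infty$. Since $\sum b_i<\infty$, it is eventually constant at almost every point. Its limit $\rho$ therefore satisfies $0<\rho\le1$ almost everywhere. Put $d\mu=\rho^2dx$. The computation of Lemma \ref{mom} gives $\mu(Q)\simeq a^{2j}D_j^2$ for cells of generation $j$, and then $V(x,r)\simeq\Psi(r)$ for all $r>0$.

Consider on $L^2(\mu)$ the closure of the Euclidean Dirichlet integral on $C_0^\infty(\R^2)$. This is a strongly local regular Dirichlet form, namely a time change of the Euclidean one. Its harmonic functions and capacities are the Euclidean ones, so $(HK_\Psi)$ follows as in Section \ref{surf}. Its energy measures are $(|\partial_1u|^2+|\partial_2u|^2)\,dx$. They are absolutely continuous with respect to $\mu$, because $\rho>0$ almost everywhere.

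(b) Denote the energy measure of $u$ by $\Gamma(u)$. It is shown in \cite[Section 3]{KM}, by approximation with piecewise harmonic functions, that it suffices to prove the following: if a bounded function $u$ in the form domain is harmonic in an open set $U$, then $\Gamma(u)$ is singular on $U$. This reduction does not involve the growth of $\Psi$.

Suppose that the absolutely continuous part of $\Gamma(u)$ is non-zero on $U$. By the Lebesgue differentiation theorem there are $r_*,\delta>0$ and a bounded set $G$ of positive measure, whose $4r_*$-neighbourhood lies in $U$, such that
\[
\delta\le\Gamma(u)(B(x,r))/V(x,r)\le1/\delta\qquad(x\in G,\ r\le5r_*).
\]
The proof of Lemma \ref{porous} uses only geodesics, \eqref{vol}, \eqref{PI} and \eqref{cacc}. So it applies with $d\Gamma(u)$ in place of $|\nabla u|^2d\mu$. Together with \eqref{amgm}, it gives $\sum_{j<0}r_{j-N}/r_j<\infty$ for some $N$, contrary to the assumption.
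\end{proof}

\appendix
\section*{Appendix: Two-sided heat kernel estimates}
\renewcommand{\theequation}{A.\arabic{equation}}
\setcounter{equation}{0}

Consider a strongly local regular Dirichlet form on an unbounded complete geodesic space satisfying $(D)$, for instance a doubling manifold. Here $B$ denotes a ball with centre $x_B$ and radius $r$. There are an integer $\nu$ and a number $\alpha>0$ such that
\begin{gather}
(R/r)^\alpha\lesssim V(x,R)/V(x,r)\lesssim(R/r)^\nu\qquad(r\le R),\label{vol}\\
\mu\big(B\setminus(1-\delta)B\big)\lesssim\delta^\alpha\mu(B)\qquad(0<\delta<1).\label{ann}
\end{gather}
For the second estimate see \cite{Bu}.

By \cite[Theorem 3.14]{GH} and \cite{GT}, $(HK_\Psi)$ holds if and only if, for some $K>1$ and all $B$, the following two conditions hold:
\begin{itemize}
\item $\sup_Bu\lesssim\inf_Bu$ for every non-negative harmonic function $u$ in $KB$;
\item $\operatorname{Cap}(B,KB)\simeq\mu(B)/\Psi(r)$.
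\end{itemize}

Assume $(HK_\Psi)$ from now on. The following consequences are standard \cite{BBK,GHL,GT}. The Poincar\'e and Friedrichs inequalities hold:
\begin{equation}\label{PI}
\fint_B|f-f_B|^2\lesssim\Psi(r)\fint_{2B}|\nabla f|^2,\qquad\|v\|_2\lesssim\sigma(r)\|\nabla v\|_2\ \text{ for }v\in H^1_0(B).
\end{equation}
For every $n$, the exit time $\tau_B$ of the diffusion from $B$ satisfies
\begin{equation}\label{exit}
\mathbb P_{x_B}(\tau_B\le t)\lesssim\big(t/\Psi(r)\big)^n .
\end{equation}

Let $\psi$ be smooth, with values in $[0,1]$, equal to $0$ on $[0,1/3]$ and to $1$ on $[2/3,1]$. Put $\chi=\psi(P_t\one_{3B/2})$, with $t=c\Psi(r)$ and $c$ small. By \eqref{exit}, $\chi=1$ on $B$ and $\chi$ has compact support in $2B$. Moreover
\begin{equation}\label{cut}
\|\nabla\chi\|_q\lesssim\mu(B)^{1/q}/\sigma(r)
\end{equation}
for $q=2$, by the spectral theorem. The same holds for every $q$ such that $(R_q)$ holds, by the analyticity of $P_t$ on $L^q$.

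If $u$ is harmonic in $4B$, the mean value inequality and integration by parts against $\chi^2$ give, for every constant $c$,
\begin{equation}\label{cacc}
\sup_{2B}|u-c|^2+\Psi(r)\fint_B|\nabla u|^2\lesssim\fint_{4B}|u-c|^2 .
\end{equation}
The upper bound gives $h_t(x,y)\lesssim V(x,D)^{-1}\min(1,t/\Psi(D))$, where $D=d(x,y)$. Integrating against $t^{-3/2}dt$, we obtain, for $v\in H^1$ supported in $B$,
\begin{equation}\label{tail}
|\Delta^{1/2}v(y)|\lesssim\frac{\|v\|_1}{V(x_B,D)\,\sigma(D)}\qquad\text{when }D=d(x_B,y)\ge2r .
\end{equation}
Finally, on any manifold, $\Delta^{-1/2}(I-P_t)=\pi^{-1/2}\int_0^\infty\big(s^{-1/2}-\one_{s>t}(s-t)^{-1/2}\big)P_s\,ds$. Hence
\begin{equation}\label{smooth}
\|\Delta^{-1/2}(I-P_t)\|_{p\to p}\lesssim\sqrt t\qquad(1\le p\le\infty).
\end{equation}

\end{document}
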